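# Entropic hypocoercivity for the hyperbolic $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove hypercontractivity and exponential decay of relative entropy for the canonical stochastic quantization of the lattice $\Phi^4_3$ model, at every coupling, mass and friction. The relaxation time is at most a fixed power of $\rho^{-1}+\log L$, where $L$ is the side of the torus and $\rho$ is the logarithmic Sobolev constant of the field. It is therefore bounded uniformly in the lattice spacing in every finite volume, and it is polylogarithmic in the volume throughout the high-temperature phase. The proof conditions the stationary dynamics on its two endpoints and decomposes the entropy along the Polchinski flow. Dispersion averages out the force of the smallest scales, a coupling controls each high frequency shell, and optimal transport controls the remaining modes.

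## 1. Introduction

Bauerschmidt and Dagallier [BD] proved a logarithmic Sobolev inequality for the $\Phi^4_3$ measure that is uniform in the lattice spacing, and also in the volume throughout the high-temperature phase. It makes the Glauber dynamics hypercontractive. We study the same question for the canonical stochastic quantization
$$\partial_t^2\varphi+\gamma\partial_t\varphi=\Delta\varphi-\lambda\varphi^3-(m-\infty)\varphi+\sqrt{2\gamma}\,\xi ,\tag{1.1}$$
where $\xi$ is space-time white noise. The noise reaches the field only through its momentum, so relaxation is a problem of hypocoercivity [Vi].

Dimension-free hypocoercive estimates are known for convex and semiconvex potentials [CLW, Lu, LL2, LL3]. Renormalization destroys semiconvexity, and two recent papers address this. Li and Lu [LL1] prove entropy decay when the smoothed interaction Hessian along the Polchinski flow of [BB] is small in $L^2$ of the scale. Their criterion covers weakly coupled sine–Gordon with $\beta<4\pi$, uniformly in the volume. Barashkov, Di Gesù and Laarne [BDL] obtain $L^2$ decay for $\Phi^4_2$ and sine–Gordon. They also give an $L^2$ estimate for $\Phi^4_3$ on the unit torus, and leave its volume dependence open. We do not use their results. For the undamped equation, invariance of the Gibbs measure is a theorem of Bringmann, Deng, Nahmod and Yue [BDNY].

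Two features place (1.1) outside the criterion of [LL1]. The interaction is unbounded, and a law of finite entropy can charge fields on which its Hessian is arbitrarily large. Moreover, power counting gives the smoothed Hessian a size $s^{-1/2}$ at heat-kernel scale $s$, which is not square integrable. Correspondingly, each dyadic scale contributes the same amount to the variance of the force on a fixed mode.

Our main result, Theorem 3.1, states that the lattice version of (1.1) is hypercontractive after a time
$$T\le C(\rho^{-1}+\log L)^K,$$
with $K$ absolute and $C$ depending only on $\lambda,m,\gamma$. Theorem 3.2 deduces exponential decay of entropy on this time scale, for every initial law of finite entropy. No parameter is assumed small.

We do not remove the factor $\log L$, and the exponent $K$ is far from optimal. The estimates pass to continuum limits of the two-time laws (Corollary 3.3), but we do not construct the continuum dynamics. The methods we borrow are credited in §3.2.

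## 2. Preliminaries

### 2.1. The lattice model and its Langevin dynamics

Let $L\ge1$ and $0<\varepsilon\le1$, with $L/\varepsilon$ an even integer, and let $\Omega=\varepsilon\mathbb Z^3/L\mathbb Z^3$. We write $\int f=\varepsilon^3\sum_xf(x)$. Inner products, gradients of functionals and the norms $\|\cdot\|_r$ refer to this measure, and $\|\cdot\|=\|\cdot\|_2$. Sobolev norms use lattice differences. Let $A=-\Delta_\varepsilon+1$, and let $\Gamma$ denote both $A^{-1}$ and its kernel. Let $\mathsf H_j(\cdot\,;c)$ be the Hermite polynomials with variance $c$.

For $\lambda>0$ and $m\in\mathbb R$, set
$$V(\varphi)=\int\Big(\frac\lambda4\mathsf H_4(\varphi;\Gamma(0))+\frac b2\varphi^2\Big),\qquad b=m-1+6\lambda^2\int\Gamma(x)^3,\qquad F=\nabla V.$$
The measure $\nu\propto e^{-V}\mathsf N(0,\Gamma)$ is the $\Phi^4_3$ measure of [BD]. For $\gamma>0$, the process $z_t=(\varphi_t,\pi_t)$ solves
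$$d\varphi=\pi\,dt,\qquad d\pi=-(A\varphi+F(\varphi)+\gamma\pi)\,dt+\sqrt{2\gamma}\,d\mathsf W.\tag{2.1}$$
It preserves $\mu=\nu\otimes\mathsf N(0,\mathrm{Id})$. We write $\mathcal P_t$ for its semigroup, $\mathcal A$ for the Hamiltonian part of its generator, and $\mathbf P$ for the stationary law of the path on $[0,1]$. Time reversal combined with $\pi\mapsto-\pi$ preserves $\mathbf P$.

Fix $\rho\in(0,1]$ such that, for all laws $\sigma$,
$$\operatorname{Ent}(\sigma|\nu)\le\frac1{2\rho}\mathcal I(\sigma),\qquad \mathcal I(\sigma)=\mathbb E_\sigma\Big\|\nabla\log\frac{d\sigma}{d\nu}\Big\|^2.\tag{2.2}$$
By [BD, Theorem 1.1(i) and the discussion after it], $\rho$ can be chosen independently of $\varepsilon$ for all $\lambda,m,L$. It can also be chosen independently of $L$ in the high-temperature phase, where the susceptibility $\int\mathbb E_\nu[\varphi(0)\varphi(x)]$ is bounded in $\varepsilon$ and $L$.

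### 2.2. Frequencies and moment bounds

The modes $e^{2\pi ik\cdot x}$ are indexed by $k\in(L^{-1}\mathbb Z/\varepsilon^{-1}\mathbb Z)^3$, and $|k|$ is the sup distance to $0$. The eigenvalues of $A$ are
$$\omega_k^2=1+|\mathsf s(k)|_2^2\asymp(1+|k|)^2,\qquad \mathsf s_i(k)=2\varepsilon^{-1}|\sin\pi\varepsilon k_i|.$$
The letters $M,N$ denote powers of two. Let $\Pi_M$ project onto the space $\mathcal X_M$ of real fields with frequencies $|k|\le M$, and let $\nu_M,\mu_M$ be the corresponding marginals. The *shell* $M$ is $\{M<|k|\le2M\}$. We allow $M$ to exceed the lattice cutoff.

Constants $C,c$, and those implicit in $\lesssim$, depend only on $\lambda,m,\gamma$. The letter $K$ denotes absolute exponents, which may change from line to line. Put
$$\ell_M=\rho^{-1}+\log(LM),\qquad \Lambda=2L/\rho.$$
For a random variable $X$ at equilibrium, we write
$$X\preceq M^a\quad\text{if}\quad\|X\|_{L^p}\le C(p\ell_M)^KM^a\ \text{ for all }p\ge1.$$
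We write $X\prec M^a$ if this holds with $p\Lambda\ell_M$ in place of $p\ell_M$. Both relations are stable under products and conditional expectations.

Gaussian domination [FSS] gives $\mathbb E_\nu e^{\langle\varphi,f\rangle}\le e^{\langle f,(-\Delta)^{-1}f\rangle/2}$ when $\int f=0$. This is where we need $L/\varepsilon$ even. Using it for $(1-\Pi_1)f$, and Herbst's argument from (2.2) for $\Pi_1f$, we obtain
$$\mathbb E_\nu e^{\langle\varphi,f\rangle}\le e^{C\rho^{-1}\langle f,\Gamma f\rangle}.\tag{2.3}$$
A field $f$ with frequencies $\lesssim M$ satisfies $\|f\|_\infty\le(CnM)^{3/2n}\|f\|_{2n}$, by Cauchy–Schwarz in Fourier space applied to $f^n$. Taking $n\approx p+\log(LM)$ shows that, for such fields,
$$f(x)\preceq M^a\ \text{uniformly in }x\quad\Longrightarrow\quad\|f\|_\infty\preceq M^a.\tag{2.4}$$
In particular $\|\Pi_M\varphi\|_\infty\preceq M^{1/2}$.

### 2.3. Entropy inequalities

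We write $S(X)$ for differential entropy, and $\operatorname{Ent}(X|\cdot)$ for the relative entropy of the law of $X$. For a pair $z=(\varphi,\pi)$, let $\operatorname{Ent}_v(z)$ be the mean entropy of the law of $\pi$ given $\varphi$, relative to $\mathsf N(0,\mathrm{Id})$. It satisfies $\mathbb E\|\mathbb E[\pi|\varphi]\|^2\le2\operatorname{Ent}_v(z)$. We use four known facts in finite dimension.

**(E1)** Let $\tilde\mu$ be the invariant law of (2.1) with $V$ replaced by a function in $C_b^\infty$. If $Z$ solves that equation with an additional adapted drift $v$ in the momentum, then Girsanov's theorem and data processing give
$$\operatorname{Ent}(Z_t|\tilde\mu)\le\operatorname{Ent}(Z_s|\tilde\mu)+\frac1{4\gamma}\int_s^t\mathbb E\|v\|^2.$$

**(E2)** [PW, Propositions 1 and 2] If $\xi$ is an independent standard Gaussian in $\mathbb R^d$, then
$$|S(X+\varsigma\xi)-S(Y+\varsigma\xi)|\lesssim\varsigma^{-2}\big(\|X\|_{L^2}+\|Y\|_{L^2}+\varsigma\sqrt d\big)\|X-Y\|_{L^2}.$$

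**(E3)** [ALZ, Theorem 3.1] Suppose that a measure on $\mathbb R^{d_1}\times\mathbb R^{d_2}$ has a potential with Hessian between $\alpha_1>0$ and $\alpha_2$. Then any entropy relative to it is at most $\alpha_2/\alpha_1$ times the sum of the two conditional relative entropies of one block given the other.

**(E4)** Let $dY^\varphi=Y^\pi dt$ and $dY^\pi=\mathsf a\,dt+\sqrt{2\gamma}\,d\mathsf W$. Assume $\int\mathbb E\|\mathsf a\|^2<\infty$, that $Y_0$ has finite entropy and second moment, and that the momentum Fisher information is integrable in time. Let $\sigma$ have finite entropy and second moment. Let $T_t$ be the Brenier map from the law of $Y^\varphi_t$ to $\sigma$, and put $h_t=Y^\varphi_t-T_t(Y^\varphi_t)$. Then, in distributions,
$$\frac{d^2}{dt^2}\frac12\mathbb E\|h_t\|^2\le2\operatorname{Ent}_v(Y_t)+S(Y^\varphi_t)-S(\sigma)+\mathbb E\langle h_t,\mathsf a_t\rangle.$$
This is the entropy comparison inequality for finite-action paths of [LL3, Section 4], which originates in [Lu]. We have applied it with the potential $|x|^2/2$, for which the quadratic terms cancel exactly.

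## 3. Main results

### 3.1. Hypercontractivity and entropy decay

**Theorem 3.1 (Hypercontractivity).** *Let $\lambda>0$, $m\in\mathbb R$ and $\gamma>0$. For all $\varepsilon,L,\rho$ as in §2.1, there is a time*
$$T\le C(\rho^{-1}+\log L)^K$$
*such that $\|\mathcal P_tf\|_{L^q(\mu)}\le\|f\|_{L^p(\mu)}$ whenever $1<p\le q$ and $q-1\le(3/2)^{\lfloor t/T\rfloor}(p-1)$. The same holds for $\mathcal P_t^*$.*

**Theorem 3.2 (Entropy decay).** *With the same $T$, every solution of (2.1) with finite initial entropy satisfies*
$$\operatorname{Ent}(z_t|\mu)\le(2/3)^{\lfloor t/T\rfloor}\operatorname{Ent}(z_0|\mu).$$
*In particular, $T$ is bounded uniformly in $\varepsilon$ for all $\lambda,m,\gamma,L$. Throughout the high-temperature phase, $T\le C'(1+\log L)^K$ with $C'$ independent of $\varepsilon$ and $L$.*

Linearizing at equilibrium gives the same decay for $\operatorname{Var}_\mu(\mathcal P_tf)$.

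**Corollary 3.3 (Continuum limits).** *Fix $L$ and $t$, and identify lattice fields with trigonometric polynomials. The laws of $(z_0,z_t)$ under the stationary dynamics are tight in $(H^{-2})^4$ as $\varepsilon\to0$. The transition kernel of every limit point satisfies the bounds of Theorems 3.1 and 3.2.*

Appendix C derives these results from the following estimate.

**Proposition 3.4 (Small sets).** *There is $\delta\in(0,1]$ with $\delta\ge c(\rho^{-1}+\log L)^{-K}$ such that, for all $H\ge\log2$ and all Borel sets with $\mu(E_0),\mu(E_1)\le e^{-H}$,*
$$\mathbf P(z_0\in E_0,\ z_1\in E_1)\le e^{-(1+\delta)H}.$$

### 3.2. Strategy of the proof

Suppose the bound fails, and condition $\mathbf P$ on the event in question. The conditioned process has entropy close to $H$ at all times, while the time integral of its momentum entropy is $O(\delta H)$. Forward and backward semigroups are combined in this way in [LL2]. We choose a frequency $N$ polynomial in $H$ and $\Lambda$, and show that neither the modes above $N$ nor those below it can hold the entropy.

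Section 4 solves the Polchinski equation to second order, with a remainder that is small in the sup norm. Controlling such a remainder by a backward equation follows [BG, Du, GM].

Section 5 shows that the force of the shell $M$ on a slow mode has a time integral of size $M^{-a}$. This is a Boltzmann–Gibbs principle in the sense of [GoJ, GuJ], but its source is dispersion rather than dissipation.

Section 6 uses this to give the modes below $M$ an approximately closed equation. The matched noise and the force defect come from [LL1], and the regularity argument adapts [DR]. Only $O(\log M)$ scales then contribute to the force defect.

Section 7 treats each shell above $N$ by a coupling with change of measure, as in [GW]. It treats the modes below $N$ by (E4), with a comparison law obtained from a short run of the Glauber dynamics. To control the Bregman remainder around this atypical law, we test its Brenier displacement against convex functionals, in the spirit of [Ca].

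## 4. The Polchinski flow to second order

### 4.1. The effective force

In this section $s\in[j,j+1]$ and $M=2^j$, with $j\ge0$. Set
$$\dot\Gamma_s=\Gamma(\Pi_{2M}-\Pi_M),\qquad\Gamma_s=\Gamma\Pi_1+\int_0^s\dot\Gamma_u\,du,\qquad D_s=\Gamma-\Gamma_s.$$
Given $\varphi\sim\nu$, put $y_j=\Pi_M\varphi$ and join these values by independent Brownian bridges with covariance rate $\dot\Gamma_s$. By (2.3) and (2.4), $\|y_s\|_\infty\preceq M^{1/2}$. Let $\mathcal F_s$ be the filtration of $y$, and define $e^{-V_s(y)}=\mathbb E\,e^{-V(y+\zeta)}$ with $\zeta\sim\mathsf N(0,D_s)$. Then [BBD]
$$dy_s=-\dot\Gamma_s\nabla V_s(y_s)\,ds+dB_s,\qquad\nabla V_s(y_s)=\mathbb E[F(\varphi)|\mathcal F_s],$$
where $B$ is an $\mathcal F_s$-Brownian motion with covariance rate $\dot\Gamma_s$. We write $F_M=\nabla V_j(\Pi_M\varphi)$. Note that $\nu_M\propto e^{-V_j}\mathsf N(0,\Gamma\Pi_M)$.

With $\mathsf H_i=\mathsf H_i(y;\Gamma_s(0))$, define $W_s=W^{\rm I}_s+W^{\rm II}_s$ by
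$$W^{\rm I}_s=\frac\lambda4\int\mathsf H_4,\qquad W^{\rm II}_s=\frac b2\|y\|^2-\frac{\lambda^2}2\Big(\langle\mathsf H_3,D_s\mathsf H_3\rangle+\frac92\langle\mathsf H_2,D_s^{\circ2}\mathsf H_2\rangle+6\langle y,D_s^{\circ3}y\rangle\Big).$$
Here $D^{\circ i}$ is convolution with the $i$-th pointwise power of the kernel of $D$. Up to a constant, $\lambda^2$ times the bracket is the variance of $\frac\lambda4\int\mathsf H_4(y+\zeta;\Gamma(0))$. Hence
$$\Big(\partial_s+\tfrac12\dot\Gamma_s:\nabla^2\Big)W_s=\tfrac12\langle\nabla W^{\rm I}_s,\dot\Gamma_s\nabla W^{\rm I}_s\rangle+\text{const},\tag{4.1}$$
and $W_s=V$ once $D_s=0$. The next lemma is proved in Appendix A.

**Lemma 4.1.** *Let $y\in\mathcal X_{2M}$ with $\|y\|_\infty\le\mathsf bM^{1/2}$, $\mathsf b\ge1$. Up to a factor $C(\mathsf b\ell_M)^K$,*
$$\|\nabla W^{\rm I}_s\|_\infty\le M^{3/2},\qquad\|\nabla W^{\rm II}_s\|_\infty\le M^{1/2},$$
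*and the operators $\nabla^2W^{\rm I}_s$, $\nabla^2W^{\rm II}_s\Pi_{2M}$, $\dot\Gamma_s$, $\Pi_M$ have norms at most $M$, $1$, $M^{-2}$, $1$ on every $L^r(\Omega)$. Also $\|(1-\Pi_M)g\|_r\lesssim\ell_M^KM^{-1}\|g\|_{W^{1,r}}$ for $g\in\mathcal X_{4M}$.*

**Proposition 4.2.** *The remainder $R_s=\nabla V_s(y_s)-\nabla W_s(y_s)$ satisfies $\|R_s\|_\infty\preceq M^{-1/2}$. Uniformly in $M'=2^{j'}\ge M$,*
$$\Big\|F_{M'}-F_M-\int_j^{j'}\nabla^2W_s\,dB_s\Big\|_\infty\preceq M^{-1/2}.\tag{4.2}$$

*Proof.* By (4.1) and Itô's formula,
$$d\nabla W_s=\nabla^2W_s\,dB-(J_s+\nabla^2W_s\dot\Gamma_sR_s)\,ds,\qquad J=\nabla^2W^{\rm II}\dot\Gamma\nabla W+\nabla^2W^{\rm I}\dot\Gamma\nabla W^{\rm II}.$$
Since $\nabla V_s(y_s)$ is a martingale and $R_s$ vanishes for large $s$,
$$R_s=-\mathbb E\Big[\int_s^\infty(J_u+\nabla^2W_u\dot\Gamma_uR_u)\,du\,\Big|\,\mathcal F_s\Big].\tag{4.3}$$
Lemma 4.1 gives $\|J_s\|_\infty\preceq M^{-1/2}$ and $\beta_s:=\|\nabla^2W_s\dot\Gamma_s\|_{\infty\to\infty}\preceq M^{-1}$.

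For $p\ge2$, call $(p,s)$ admissible if $2^s\ge C_1(p\ell_1)^{K_1}$, with $C_1,K_1$ large. Let $\mathcal N$ be the supremum over admissible pairs of the $L^p$ norm of $\|R_s\|_\infty$. It is finite, because $R_s=0$ for large $s$. If $(p,s)$ is admissible, so is $(2p,s+K_1)$. Jensen's inequality for the martingale $\nabla V_s$ and Lemma 4.1 then bound the $L^{2p}$ norm of $\|R_s\|_\infty$ by $\mathcal N+M^2$.

Admissibility also gives $\|\beta_s\|_{L^{20p}}\le M^{-3/4}$, and so $\|\beta_s\mathbf 1_{\beta_s>M^{-1/2}}\|_{L^{2p}}\le M^{-3}$. The $L^p$ norm of $\beta_s\|R_s\|_\infty$ is therefore at most $M^{-1/2}\mathcal N+M^{-3}(\mathcal N+M^2)$. By (4.3), $\mathcal N\le1+\mathcal N/2$.

For a pair that is not admissible, Jensen's inequality from the first admissible scale gives the bound $C(p\ell_1)^K$. Thus $\|R_s\|_\infty\preceq1$. Inserting this in (4.3) proves the first claim, and the Itô formula above gives (4.2). ∎

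In particular, the Burkholder–Davis–Gundy inequality gives, for every $v\in\mathcal X_M$ that is a function of $\Pi_Mz$,
$$\|\langle v,F_{M'}-F_M\rangle\|_{L^p}\le C(p\Lambda\ell_{M'})^K\big\|\|v\|\big\|_{L^{2p}}.\tag{4.4}$$

### 4.2. Typical fields and truncated potentials

Start $B$ from an independent $B_0\sim\mathsf N(0,\Gamma\Pi_1)$, so that $B_s\sim\mathsf N(0,\Gamma_s)$. Since $\|\dot\Gamma_s\nabla V_s\|_\infty\preceq M^{-1/2}$,
$$y_s=B_s+\Theta_s,\qquad\|\Theta_s\|_\infty\preceq1,\qquad\|\Theta_{j+1}-\Theta_j\|_\infty\preceq M^{-1/2}.\tag{4.5}$$

**Lemma 4.3.** *Let $\ell=C\ell_N^K$ with $C,K$ large. With $\nu_N$-probability at least $1-N^{-100}$, we have $\|\varphi\|_\infty\le\ell N^{1/2}$ and, for every field $g$,*
$$\Big|\int\mathsf H_2(\varphi)g\Big|\le\ell\|g\|_{W^{1,1}},\qquad\Big|\int\varphi g\Big|\le\ell\|g\|_1^{1/2}\|g\|_{W^{1,1}}^{1/2}.\tag{4.6}$$
*Here $\mathsf H_2$ has variance $(\Gamma\Pi_N)(0)$. We call such $\varphi$ typical.*

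*Proof.* Let $\mathcal G$ be $\Gamma$ or a lattice difference of $\Gamma$. Then $\|\mathcal G\|_1\lesssim1$ and $\|\Pi_{4M}\mathcal G\|^2\lesssim M$. We have $d\mathsf H_2(y_s)=2y_s\,dy_s$. At each point, the martingale part of $\mathcal G*\mathsf H_2(y_s)$ has quadratic variation rate $\lesssim M^{-2}\|y_s\|_\infty^2M\preceq1$. The drift is $\preceq1$ as well. By (2.4), $\|\mathcal G*\mathsf H_2(\Pi_N\varphi)\|_\infty\preceq N^0$. Writing $\mathsf H_2=A\Gamma\mathsf H_2$ and summing by parts gives the first bound, with a random constant $\preceq N^0$.

Each shell component $\psi$ of $\varphi$ satisfies $\|\psi\|_\infty\preceq M^{1/2}$ and $\|\mathcal G*\psi\|_\infty\preceq M^{-1/2}$, by (2.3). So $|\int\psi g|$ is controlled both by $M^{1/2}\|g\|_1$ and by $M^{-1/2}\|g\|_{W^{1,1}}$. Take the geometric mean and sum over the shells. Markov's inequality with $p\approx100\log N$ makes the constants deterministic. ∎

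Let $a_M=C(M\ell_M)^{1/2}$ and $r_s=(|y_s|-2a_M)_+$. For $C$ large, $\|(|B_s|-a_M)_+\|_6$ has mean at most $1$. By the Sobolev inequality it is a Lipschitz function for the Cameron–Martin norm. Gaussian concentration and (4.5) give $\|(|y_s|-a_M)_+\|_6\prec1$. Since $r_s\le a_M^{1-i}(|y_s|-a_M)_+^i$ for $i=3,6$,
$$\|r_s\|_2\prec M^{-1},\qquad\|r_s\|_1\prec M^{-5/2}.\tag{4.7}$$

Fix a smooth odd $\vartheta$ with $\vartheta(x)=x$ for $|x|\le2a_M$, constant for $x\ge4a_M$, and with $0\le\vartheta'\le1$ and $|\vartheta''|\lesssim1/a_M$. On $\mathcal X_M$ define
$$\widetilde W_M(\varphi)=W_j(\Pi_M\vartheta(\varphi)),\qquad\widehat W_M(\varphi)=W^{\rm I}_j(\varphi)+W^{\rm II}_j(\Pi_M\vartheta(\varphi)).$$

**Lemma 4.4.** *The function $\widetilde W_M$ belongs to $C_b^\infty$, and its Hessian is $\lesssim\ell_M^KM$. The Hessian of $\widehat W_M-W^{\rm I}_j$ is $\lesssim\ell_M^K$ on every $L^r(\Omega)$. Under $\nu_M$, both $V_j-\widetilde W_M$ and $V_j-\widehat W_M$ are within $\prec M^{-1/2}$ of a constant, and*
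$$\|\Pi_MF_M-\nabla\widetilde W_M\|\prec1,\qquad\|\Pi_MF_M-\nabla\widehat W_M\|\prec M^{-1/2}.$$

*Proof.* The Hessian bounds follow from Lemma 4.1 and the chain rule. We have $|\varphi-\vartheta(\varphi)|\le r_j$ and $|1-\vartheta'(\varphi)|\lesssim r_j/a_M$. By (4.7), the truncation changes the values of $W^{\rm I}$ and $W^{\rm II}$ by $\prec M^{-1}$. It changes their gradients in $L^2(\Omega)$ by $\prec1$ and $\prec M^{-1}$, respectively. Finally, $V_j-W_j$ has gradient $\Pi_MR_j$ on $\mathcal X_M$. For $p\ge2$, (2.2) implies $\|f-\mathbb Ef\|_{L^p}\le(p/\rho)^{1/2}\|\nabla f\|_{L^p}$ [AS]. ∎

## 5. Time averages of the small-scale force

The bound (4.4) does not decay with the scale. The next proposition gains a power after integration in time.

**Proposition 5.1.** *There are absolute constants $a,c_1>0$ with the following property. Let $M\ge C\Lambda^K$, and let $e(x)$ be $\cos2\pi k\cdot x$ or $\sin2\pi k\cdot x$ with $|k|\le M^{c_1}$. Then, for $t\le1$ and $p=M^{c_1}$,*
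$$\Big\|\int_0^t\langle e,F_{2M}-F_M\rangle(\varphi_u)\,du\Big\|_{L^p(\mathbf P)}\le M^{-a}.$$

### 5.1. A corrector from the free wave flow

We work on $\mathcal X_{2M}^2$ under $\mu_{2M}$, with $M=2^j$, $W=W_{j+1}$ and $R=R_{j+1}$. Let $\nabla^*$ be the adjoint of the phase-space gradient for $\mu_{2M}$, and $\nabla_0^*$ the adjoint for the Gaussian measure with $V=0$. For a vector field $Z=(Z^\varphi,Z^\pi)$,
$$\nabla^*Z=\nabla_0^*Z+\langle Z^\varphi,\nabla W+R\rangle.$$
Write $\varphi=\phi+\psi$, with $\phi\in\mathcal X_M$ and $\psi$ in the shell. Taking each Hermite polynomial with the Gaussian variance of its argument, define
$$\mathsf g=\lambda\langle e,\mathsf H_3(\varphi)-\mathsf H_3(\phi)\rangle,\qquad\Xi=\Big(\lambda\dot\Gamma\big[e\,(3\mathsf H_2(\phi)+3\phi\psi+\mathsf H_2(\psi))\big],\ 0\Big),$$
where $\dot\Gamma=\Gamma(\Pi_{2M}-\Pi_M)$. Then $\nabla_0^*\Xi=\mathsf g$. In fact $\Xi$ is the Cameron–Martin gradient in the shell of $\mathsf N_{\rm sh}^{-1}\mathsf g$, where $\mathsf N_{\rm sh}$ is the number operator of the shell variables.

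Let $\Phi_t$ be the flow of $\ddot\varphi+A\varphi=0$, with generator $\mathcal A_0$. Put $\tau=M^{-0.9}$ and $\Xi_t=\Phi_{-t}\Xi\circ\Phi_t$, so that $\nabla_0^*\Xi_t=\mathsf g\circ\Phi_t$. Define
$$\bar{\mathsf g}=\frac1\tau\int_0^\tau\mathsf g\circ\Phi_t\,dt,\qquad\bar\Xi=\frac1\tau\int_0^\tau\Xi_t\,dt,\qquad\chi=\int_0^\tau\Big(1-\frac t\tau\Big)\mathsf g\circ\Phi_t\,dt.$$
Then $\mathcal A_0\chi=\bar{\mathsf g}-\mathsf g$. The field $X_\chi=(-\nabla_\pi\chi,\nabla_\varphi\chi)$ satisfies $\nabla_0^*X_\chi=\mathcal A_0\chi$ and $\nabla^*X_\chi=\mathcal A_{2M}\chi$. Here $\mathcal A_{2M}$ is $\mathcal A$ with $F$ replaced by $F_{2M}$. Dispersion enters through the Gaussian estimate
$$\mathbb E_{\rm Gauss}\,\bar{\mathsf g}^2\lesssim L^KM^{-1/320},\tag{5.1}$$
which is proved in Appendix B.

Use the norm $|w|=M\|w^\varphi\|+\|w^\pi\|$. For $|t|\le\tau$ we have $|\Phi_tw|\lesssim M^{0.1}|w|$, and the factor $M^{0.1}$ is absent if $w$ lies in the shell. By (2.3) and (2.4), the position component of $\Phi_tz$ has sup norm $\preceq M^{1/2}$. Hence, at the point $\Phi_tz$,
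$$|\nabla\mathsf g[w]|\prec|w|,\quad|\nabla^2\mathsf g[w,w']|\prec M^{-3/2}|w||w'|,\quad|\Xi|\prec1,\quad|\nabla\Xi[w]|\prec M^{-3/2}|w|.$$
It follows that $\|\nabla_\pi\chi\|\prec M^{-0.8}$, and that $Z=X_\chi$ and $Z=\Xi_t$ satisfy
$$|Z|\prec M^{0.2},\qquad|\nabla Z[w]|\prec M^{-1.2}|w|.\tag{5.2}$$

**Lemma 5.2.** *If a polynomial vector field satisfies (5.2) and $Z\cdot\nabla(\nabla_0^*Z)\prec M^{2\alpha}$, then $\nabla^*Z\prec M^\alpha+M^{-1/4}$.*

*Proof.* Let $\mathsf D=\nabla_0^*Z+\langle Z^\varphi,\nabla W\rangle=\nabla^*Z-\langle Z^\varphi,R\rangle$. For even $p$, integration by parts and Hölder's inequality give
$$\|\mathsf D\|_{L^p}^2\le p\|Z\cdot\nabla\mathsf D\|_{L^{p/2}}+\|\mathsf D\|_{L^p}\|\langle Z^\varphi,R\rangle\|_{L^p}.$$
Here $\langle Z^\varphi,R\rangle\prec M^{-1.3}$. By Lemma 4.1,
$$Z\cdot\nabla\langle Z^\varphi,\nabla W\rangle=\langle Z^\varphi,\nabla^2WZ^\varphi\rangle+\langle(\nabla Z[Z])^\varphi,\nabla W\rangle\prec M^{-0.6}+M^{-0.5}.\qquad∎$$

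**Lemma 5.3.** *We have $\langle e,F_{2M}-F_M\rangle+\mathcal A_{2M}\chi\prec M^{-1/640}$ and $\chi\prec M^{-0.4}$.*

*Proof.* We first show that $\mathsf d=\langle e,F_{2M}-F_M\rangle-\nabla^*\Xi\prec M^{-1/2}$. By Proposition 4.2, $\mathsf d$ is the sum of a function of $\phi$, an error $\prec M^{-1/2}$, and
$$f=\langle e,\nabla W^{\rm II}\rangle-\langle\Xi^\varphi,\nabla W\rangle.$$
By Lemma 4.1, $\|\Pi_{2M}\nabla f\|\prec1$. So (4.5) lets us replace $\psi$ by $B_{j+1}-B_j$ in $f$, at a cost $\prec M^{-1/2}$. This increment is Gaussian and independent of $\phi$. The Gaussian Poincaré inequality in $L^p$ shows that the result is within $\prec M^{-1}$ of a function of $\phi$. Finally $\mathbb E[\mathsf d|\phi]=0$, because $\Xi$ is tangent to the shell. This proves the claim.

Next write
$$\nabla^*\Xi+\mathcal A_{2M}\chi=\nabla^*\bar\Xi-\nabla^*Z',\qquad Z'=\bar\Xi-\Xi-X_\chi.$$
Since $\nabla_0^*Z'=0$, Lemma 5.2 gives $\nabla^*Z'\prec M^{-1/4}$.

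The flow $\Phi_t$ commutes with $\mathsf N_{\rm sh}$, so $\bar\Xi$ is the shell gradient of $\mathsf N_{\rm sh}^{-1}\bar{\mathsf g}$. By (5.1) and Gaussian hypercontractivity, $\bar\Xi$ and the Cameron–Martin shell gradient of $\bar{\mathsf g}$ have norms $\prec M^{-1/640}$ at the Gaussian point $(B_{j+1},\pi)$. Moving to $(\varphi,\pi)$ is a shift $w=(\Theta_{j+1},0)$ with $|w|\prec M$. It changes both by $\prec M^{-1.4}|w|\prec M^{-0.4}$. Hence $\bar\Xi\cdot\nabla\bar{\mathsf g}\prec M^{-1/320}$, and Lemma 5.2 gives $\nabla^*\bar\Xi\prec M^{-1/640}$.

For the last claim, let $Z=\tau^{-1}\int_0^\tau(1-t/\tau)\Xi_t\,dt$. Then $|Z|\prec1$ and $\nabla_0^*Z=\chi/\tau$. Lemma 5.2 gives $\nabla^*Z\prec M^{0.05}$, so $\chi/\tau=\nabla^*Z-\langle Z^\varphi,F_{2M}\rangle\prec M^{1/2}$. ∎

### 5.2. Proof of Proposition 5.1

Take $a=10^{-3}$ and argue by downward induction on $M$. The claim is trivial above the lattice cutoff. By Lemma 5.3, it suffices to bound the time integral of
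$$\mathcal A_{2M}\chi=\mathcal A\chi+\langle\nabla_\pi\chi,F-F_{2M}\rangle.$$
Apply Itô's formula to the process and to its time reversal, whose Hamiltonian part is $-\mathcal A$, and subtract. This writes $\int_0^t\mathcal A\chi$ as $\chi(z_t)-\chi(z_0)$ plus two martingales with quadratic variation $\lesssim\int\|\nabla_\pi\chi\|^2$. It is therefore $\prec M^{-0.4}$. For a fixed large integer $K_2$, (4.4) gives $\langle\nabla_\pi\chi,F_{M^{K_2}}-F_{2M}\rangle\prec M^{-0.8}$.

Choose $c_1$ small, and $M\ge C\Lambda^K$ large. For $p=M^{c_1}$, the terms found so far then have $L^p$ norm at most $M^{-a}/2$. The choice of $c_1$ does not depend on $K_2$.

It remains to treat the shells $M'\ge M^{K_2}$. For $K_2$ large, the induction hypothesis applies to them with every mode $|k|\le2M$, in $L^{4p}$, and on every time interval of length at most $1$ by stationarity. Split $F$ at $M'$ in (2.1), and use (4.4) for $F_{M'}$. This shows that over a time $\theta$ the increment of $\Pi_{2M}z$ is at most
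$$M^K(\theta^{1/2}\log^KM'+M'^{-a})\quad\text{in }L^{4p}.$$
The same bound holds in $L^{2p}$ for the quadratic polynomial $\nabla_\pi\chi$. Now freeze $\nabla_\pi\chi$ on intervals of length $\theta=M'^{-a/2}$. Use the induction hypothesis for the frozen part and (4.4) for the error. This gives
$$\Big\|\int_0^t\langle\nabla_\pi\chi,F_{2M'}-F_{M'}\rangle\Big\|_{L^p}\le M^K\big(\theta^{-1}M'^{-a}+\theta^{1/2}\log^KM'\big)\le M^KM'^{-a/5}.$$
The sum over $M'\ge M^{K_2}$ is at most $M^{-1}$ for $K_2$ large. ∎

## 6. Coarse graining of the conditioned dynamics

### 6.1. The conditioned process

From now on, suppose that the inequality of Proposition 3.4 fails for some $\delta\le1$, $H$, $E_0$ and $E_1$. We will bound $\delta$ from below. Let $\mathbf Q=\mathbf P(\,\cdot\,|z_0\in E_0,z_1\in E_1)$, so that $d\mathbf Q/d\mathbf P\le e^{2H}$. In Sections 6 and 7 the process $z$ has law $\mathbf Q$.

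Under $\mathbf Q$, equation (2.1) has the additional drift $u_t=2\gamma\nabla_\pi\log\mathcal P_{1-t}\mathbf 1_{E_1}(z_t)$. Moreover [Le],
$$\operatorname{Ent}(z_0|\mu)+\frac1{4\gamma}\int_0^1\mathbb E\|u\|^2=\operatorname{Ent}(\mathbf Q|\mathbf P)\le(1+\delta)H.$$
Both $z_0$ and $z_1$ have entropy at least $H$. The same identity holds for the reversed process, with $\mathcal P_t^*\mathbf 1_{E_0}$. The density of $z_t$ is proportional to the product $\mathcal P_t^*\mathbf 1_{E_0}\cdot\mathcal P_{1-t}\mathbf 1_{E_1}$. Hence its momentum Fisher information has time integral at most $4\delta H/\gamma$. The Gaussian logarithmic Sobolev inequality, and the entropy identity on $[t,1]$, give
$$\int_0^1\big(\mathbb E\|u_t\|^2+\operatorname{Ent}_v(z_t)\big)dt\lesssim\delta H,\qquad|\operatorname{Ent}(z_t|\mu)-H|\le\delta H.\tag{6.1}$$

Let $N$ be the least power of two above $C_0(\Lambda(1+H))^{K_0}$. The constants $C_0,K_0$ are chosen after all other exponents. Under any law with density at most $e^{2H}$, the $L^p$ norm is at most $e$ times the equilibrium $L^{p+2H}$ norm. So for $M\ge N$ and $p\le10^5$, and for the finitely many bounds that we use,
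$$X\prec M^\alpha\quad\Longrightarrow\quad\|X\|_{L^p}\le M^{\alpha+1/200}\ \text{ under such a law.}\tag{6.2}$$
In the same way, Proposition 5.1 gives, for $M\ge N$ and $M'\ge M^K$,
$$\sup_{t\le1}\Big\|\Pi_M\int_0^t(F-F_{M'})\Big\|_{L^{100}(\mathbf Q)}\le M^KM'^{-a}.\tag{6.3}$$

### 6.2. The force defect

Fix $M=2^j\ge N$, and write $X_t=\Pi_Mz_t$. The entropy above frequency $M$ is
$$\mathcal E_M(t)=\operatorname{Ent}(z_t|\mu)-\operatorname{Ent}(X_t|\mu_M).$$
For an absolute integer $K_3$, fixed in Proposition 6.2, the force defect is
$$n_t=\mathbb E\big[\Pi_M(F_{M^{K_3}}-F_M)(\varphi_t)\,\big|\,X_t\big].$$

**Lemma 6.1.** *We have $\mathbb E\|n_t\|^2\le M^{1/10}$. Moreover $n_t=\Pi_M(n'+n'')$, where*
$$\mathbb E\|n'\|^2\lesssim\ell_M^K\,\mathcal E_M(t),\qquad\mathbb E\|n''\|_{4/3}^2\le M^{-1/2}.$$

*Proof.* Attach the bridges of §4.1 to $\varphi_t$, and add $X_t$ to the filtration from scale $j$ on. By Girsanov's theorem [Le], $B$ acquires a drift $\dot\Gamma_s^{1/2}l_s$ with $\frac12\mathbb E[\int\|l\|^2|X_t]\le\mathcal E(X_t)$. Here $\mathcal E(X_t)$ is the relative entropy of $z_t$ given $X_t$, and its mean is $\mathcal E_M(t)$. If $g$ is the density of $X_t$ relative to $\mu_M$, then $\mathcal E(X_t)\le2H-\log g(X_t)$. Since $\mathbf Q(g(X_t)\le e^{-x})\le e^{-x}$, we get $\|\mathcal E(X_t)\|_{L^2}\lesssim H$.

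By (4.2), up to an error that is $\prec M^{-1/2}$ before conditioning,
$$n_t=\Pi_M\,\mathbb E\Big[\int_j^{K_3j}\nabla^2W_s\,\dot\Gamma_s^{1/2}l_s\,ds\,\Big|\,X_t\Big].$$
On $L^2(\Omega)$ the operator $\nabla^2W_s\dot\Gamma_s^{1/2}$ has norm $\preceq1$. The conditional Cauchy–Schwarz inequality and (6.2) give the first claim.

For the second, truncate at the scale of $s$ and write
$$\nabla^2W_s=3\lambda\mathsf H_2(\vartheta(y_s))+\big[3\lambda(y_s^2-\vartheta(y_s)^2)+\nabla^2W_s^{\rm II}\big].$$
After composition with $\dot\Gamma_s^{1/2}$, the first term has norm $\lesssim\ell_M$ on $L^2$, surely. It defines $n'$. By (4.7), $\|y_s^2-\vartheta(y_s)^2\|_4\prec2^{s/4}$. So the bracket, composed with $\dot\Gamma_s^{1/2}$, has norm $\prec2^{-3s/4}$ from $L^2$ to $L^{4/3}$. Together with the error above it defines $n''$. ∎

### 6.3. The coarse kinetic equation

We use real Fourier coordinates of $(A^{1/2}\varphi,\pi)$ on $\mathcal X_M^2$. In them the free equilibrium is a standard Gaussian, of dimension at most $M^4$. Let $I=[\frac18,\frac78]$.

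**Proposition 6.2.** *For $M\ge N$ there is a process $Y$ in $\mathcal X_M^2$ with*
$$dY^\varphi=Y^\pi dt,\qquad dY^\pi=(-AY^\varphi-\gamma Y^\pi+\beta_t)\,dt+\sqrt{2\gamma}\,d\mathsf W.$$
*Its law at each time is a convolution with a fixed nondegenerate Gaussian, and:*

1. $\|Y_t-X_t\|_{L^{100}}\le M^{-100}$;
2. $\int_I|S(Y_t^J)-S(X_t^J)|\,dt\le M^{-2}$ *for every set $J$ of coordinates;*
3. $\mathbb E[\beta_t|Y_t]=\mathbb E[\Pi_M(u_t-F_M)-n_t|Y_t]+o_t$, *with* $\int_0^1\mathbb E\|o_t\|^2\le M^{-2}$.

*Proof.* Given $M'$, let $\mathsf e$ solve the linear damped wave equation with zero data and force $-\Pi_M(F-F_{M'})$. Then $Z=X-\mathsf e$ solves the free Langevin equation with the additional drift $v=\Pi_M(u-F_{M'})$. Integration by parts in Duhamel's formula and (6.3) give $\|\mathsf e_t\|_{L^{100}}\le M^KM'^{-a}$. By (4.4), $\int\mathbb E\|v\|^2\le M^K\log^KM'$.

*Step 1: regularity of $X$.* Let $\varsigma\le M^{-K}$, and take $M'$ of the order of a fixed power of $1/\varsigma$, so that $\|\mathsf e_t\|_{L^{100}}\le\varsigma^{10}$. Put $\tau=\varsigma^{1/2}$, and let $\xi$ be an independent standard Gaussian. On $[t-\tau,t]$, add to $Z$ the path, cubic in time in its position component, that goes from $\varsigma\xi$ to $0$. This needs a further drift of size $M^K\varsigma|\xi|\tau^{-2}$. Writing $\operatorname{Ent}_0$ for entropy relative to the standard Gaussian, (E1) gives
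$$\operatorname{Ent}_0(Z_t)\le\operatorname{Ent}_0(Z_{t-\tau}+\varsigma\xi)+C\int_{t-\tau}^t\mathbb E\|v\|^2+M^K\varsigma^2\tau^{-3}.$$
We have $0\le\operatorname{Ent}_0(Z_t+\varsigma\xi)\le M^K\log(1/\varsigma)$. Integrating over $t\in I$, we obtain $\int_I[S(Z+\varsigma\xi)-S(Z)]\le M^K\varsigma^{1/3}$. Since $S(Z+\varsigma\xi/2)\ge S(Z)$, (E2) gives
$$\int_I[S(X+\varsigma\xi)-S(X+\varsigma\xi/2)]\,dt\le M^K\varsigma^{1/3}.$$
Summing over $\varsigma,\varsigma/2,\dots$ bounds $\int_I[S(X+\varsigma\xi)-S(X)]$ by $M^K\varsigma^{1/3}$. The integrand is the mutual information of $\xi$ and $X+\varsigma\xi$. It is nonnegative, and it decreases when both are restricted to the coordinates $J$.

*Step 2: construction.* Let $\varsigma$ be a large negative power of $M$, and choose $M'=M^{K_3}$ so that $\|\mathsf e_t\|_{L^{100}}\le\varsigma^{10}$. Let $\xi_t$ be an independent stationary solution of the free Langevin equation on $\mathcal X_M^2$. With $\alpha=(1+\varsigma^2)^{-1/2}$, set
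$$Y=\alpha(Z+\varsigma\xi),\qquad Y'=\alpha(X+\varsigma\xi).$$
Then $Y$ solves the stated equation with $\beta=\alpha v$, and (1) holds. Step 1 and (E2) give (2).

For (3), let $w=\Pi_M(F_{M'}-F_M)-n_t$. Then $\mathbb E[w|Y'_t]=0$ and $\|w\|_{L^4}\le M^K$. Given the path of $z$, the variables $Y_t$ and $Y'_t$ are Gaussians with the same covariance, whose means differ by $\alpha\mathsf e_t$. They can be coupled so as to agree outside an event of probability $\varsigma^9$. Let $f(Y_t)=\mathbb E[w|Y_t]$ and $\bar f=f\mathbf 1_{\|f\|\le1/\varsigma}$. Then
$$\mathbb E\|f(Y_t)\|^2\le\mathbb E\langle\bar f(Y_t)-\bar f(Y_t'),w\rangle+\varsigma^2\,\mathbb E\|w\|^4\le M^K\varsigma^2.$$
Since $1-\alpha\le\varsigma^2$, (3) follows. ∎

## 7. Entropy estimates and proof of Proposition 3.4

Let $I'=[\frac14,\frac34]$.

### 7.1. The high frequencies

**Proposition 7.1.** $\displaystyle\int_{I'}\mathcal E_N(t)\,dt\lesssim\delta H+N^{-1/4}$.

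*Proof.* Fix a nonempty shell $M\ge N$, and use $X,Y$ at level $2M$. Let $\tilde\mu$ be the Gibbs measure with interaction $\widetilde W=\widetilde W_{2M}$. By the mimicking theorem [BS], there is a process $Z$ with the same one-time laws as $Y$ that solves the Langevin equation for $\tilde\mu$ with the additional drift
$$\bar v_t=\mathbb E[\beta_t+\nabla\widetilde W(Y_t^\varphi)\,|\,Y_t=\cdot\,].$$
By Proposition 6.2, Lemmas 4.4 and 6.1, and (6.1), we have $\int\mathbb E\|\bar v\|^2\lesssim M^{1/5}$.

Write a state as $(x_0,x_1,x_2)$. Here $x_0\in\mathcal X_M^2$, and $x_1,x_2$ are the shell components of $A^{1/2}\varphi$ and $\pi$. Given $x_0$, the potential of $\tilde\mu$ has Hessian between $\frac12$ and $\frac32$, by Lemma 4.4. Let $\tau\asymp M^{-1}$ be the inverse of the largest $\omega_k$ in the shell. The free flow $\Phi_\tau$ rotates $(x_1,x_2)$ into $(x_1',x_2')$, by angles in $[c,1]$. For $Z_t$, consider three conditional entropies relative to $\tilde\mu$:

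- $\mathcal E(t)$, that of $(x_1,x_2)$ given $x_0$;
- $\mathsf e(t)$, that of $x_2$ given $(x_0,x_1)$;
- $\mathsf e'(t)$, that of $x_2'$ given $(x_0,x_1')$.

Applying (E3) in the coordinates $(x_1,x_1')$ gives $\mathcal E\lesssim\mathsf e+\mathsf e'$.

To bound $\mathsf e'$, resample $x_2'$ at time $t$ from its conditional law under $\tilde\mu$, using an optimal coupling. This lowers the entropy by $\mathsf e'(t)$. By Talagrand's inequality, the displacement $\Delta$ satisfies $\mathbb E|\Delta|^2\le4\mathsf e'(t)$. Put $Z'_{t+s}=Z_{t+s}+\Phi_s\Delta$. At time $t+\tau$, the processes $Z'$ and $Z$ have the same coordinates $(x_0,x_1)$.

The position component of $\Phi_s\Delta$ has norm $\lesssim|\Delta|/M$. So $Z'$ needs only a further drift $\lesssim\ell_M^K|\Delta|$, which compensates for the friction and for the change of $\nabla\widetilde W$. By (E1) and data processing,
$$\operatorname{Ent}(Z_{t+\tau}|\tilde\mu)-\mathsf e(t+\tau)\le\operatorname{Ent}(Z_t|\tilde\mu)-\big(1-C\tau\ell_M^K\big)\mathsf e'(t)+C\int_t^{t+\tau}\mathbb E\|\bar v\|^2.$$
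Integrate over $I'$. The total entropies cancel except on two intervals of length $\tau$. By Lemma 4.4 and Proposition 6.2, they equal a constant plus $\operatorname{Ent}(X_t|\mu_{2M})\in[0,2H]$, up to an error $M^{-1/4}$ in $L^1(I)$. Thus
$$\int_{I'}\mathcal E\,dt\lesssim\int_I\mathsf e\,dt+M^{-1/4}.$$

By Proposition 6.2, replacing $Y$ by $X$ in $\mathcal E$ and $\mathsf e$ costs $O(M^{-2})$ in $L^1(I)$. Indeed, $\widetilde W$ and the potential of its marginal on $\mathcal X_M$ have gradients at most $M^3$. Next let $\mathfrak d=V_{j+1}-\widetilde W$, where $M=2^j$. Changing the reference from $\tilde\mu$ to $\mu_{2M}$ adds to $\mathcal E$ the quantity
$$\mathbb E\big[\mathfrak d-\log\mathbb E_\nu(e^{\mathfrak d}|\Pi_M\varphi)\big]\le\mathbb E\big[\mathfrak d-\mathbb E_\nu(\mathfrak d|\Pi_M\varphi)\big]\le M^{-1/4},$$
and the result is $\mathcal E_M-\mathcal E_{2M}$.

Finally, $\mathsf e$ can only increase if we condition on all of $\varphi$. By the chain rule, its sum over the shells is at most $\operatorname{Ent}_v(z_t)$. Sum over $M\ge N$ and use (6.1). ∎

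### 7.2. The low frequencies

Let $\ell=C\ell_N^K$ dominate the logarithmic factors in Lemmas 4.1, 4.3, 4.4 and 6.1 at level $N=2^j$. Write $\Pi=\Pi_N$ and $\widehat U(\varphi)=\frac12\langle\varphi,A\varphi\rangle+\widehat W_N(\varphi)$.

Let $\sigma=f\nu_N$, where $f$ is positive and $C^1$, with $f\le e^{2H}$ and $\mathcal I=\mathbb E_\sigma\|\nabla\log f\|^2<\infty$. Couple $\psi\sim\sigma$ and $\varphi\sim\nu_N$ optimally, and set
$$\eta=\psi-\varphi,\qquad\mathfrak E=\langle A\eta,\eta^3\rangle\asymp\int\eta^4+\sum_i\int\big(\eta^2+\eta(\cdot+\varepsilon e_i)^2\big)|\nabla_i\eta|^2.$$
In the next two proofs we may assume that $\varphi$ is typical and that $\|\psi\|_\infty\le N^{0.51}$. The complementary event has probability $O(N^{-100})$ by Lemma 4.3 and (6.2). By Cauchy–Schwarz it contributes $O(N^{-1})$ to every expectation.

**Lemma 7.2.** $\mathbb E\big(\|\eta\|_{H^1}^2+\mathfrak E\big)\lesssim\ell^K\mathcal I+N^{-1/2}$.

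*Proof.* Both densities are positive and $C^1$, so the Brenier map $\mathsf S:\psi\mapsto\varphi$ is a $C^1$ diffeomorphism [CF]. Let $U$ be the potential of $\nu_N$, and let $\Psi$ be a convex polynomial on $\mathcal X_N$. Integrate the field $\nabla\Psi(\eta)$ by parts once in $\psi$ and once in $\varphi$, and subtract:
$$\mathbb E\big\langle\nabla\log f(\psi)-\nabla U(\psi)+\nabla U(\varphi),\nabla\Psi(\eta)\big\rangle=\mathbb E\operatorname{tr}\big[\nabla^2\Psi\,(\nabla\mathsf S+(\nabla\mathsf S)^{-1}-2)\big]\ge0.$$
Cutoffs are removed by monotone convergence, since $\operatorname{tr}(\nabla^2\Psi\,(\nabla\mathsf S)^{\pm1})\ge0$.

Take $\Psi=\int\eta^{i+1}/(i+1)$ with $i=1,3$, and replace $U$ by $\widehat U$ using Lemma 4.4. We obtain
$$\mathbb E\big\langle A\eta+\lambda\mathsf P+\mathsf K\eta,\ \Pi\eta^i\big\rangle\le\mathbb E\langle g,\Pi\eta^i\rangle,\qquad\mathsf P=3\mathsf H_2(\varphi)\eta+3\varphi\eta^2+\eta^3.$$
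Here $\mathbb E\|g\|^2\lesssim\mathcal I+N^{-0.9}$, and $\mathsf K$ has norm at most $\ell$ on every $L^r(\Omega)$.

For $i=1$, (4.6) gives
$$\Big|\int\mathsf H_2(\varphi)\eta^2\Big|\lesssim\ell\|\eta\|\|\eta\|_{H^1},\qquad\Big|\int\varphi\eta^3\Big|\lesssim\ell\|\eta\|_4^2\big(\|\eta\|\|\eta\|_{H^1}\big)^{1/2}.\tag{7.1}$$
The marginal $\nu_N$ inherits (2.2), so $\mathbb E\|\eta\|^2\le\rho^{-2}\mathcal I$ by [OV]. Young's inequality yields
$$\mathbb E\big(\|\eta\|_{H^1}^2+\|\eta\|_4^4\big)\lesssim\ell^K\mathcal I+N^{-0.9}.$$

For $i=3$, the coercive terms are $\mathfrak E$ and $\lambda\|\eta\|_6^6$. By (4.6) and Hölder's inequality,
$$\Big|\int\mathsf H_2(\varphi)\eta^4\Big|\lesssim\ell\,\mathfrak E^{1/2}\|\eta\|_4^2,\qquad\Big|\int\varphi\eta^5\Big|\lesssim\ell\,\mathfrak E^{1/4}\|\eta\|_6^3\|\eta\|_4,\qquad|\langle\mathsf K\eta,\Pi\eta^3\rangle|\le\ell^2\|\eta\|_4^4.$$
It remains to remove the projection from $\langle\mathsf P,\Pi\eta^3\rangle$. We have $|\mathsf P|\lesssim\ell^2N|\eta|+|\eta|^3$ and $\|\eta\|_\infty\lesssim N^{0.51}$. Lemma 4.1 gives
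$$\|(1-\Pi)\eta^3\|_{4/3}\lesssim\ell N^{-1}\mathfrak E^{1/2}\|\eta\|_4,\qquad\|(1-\Pi)\eta^3\|_2\lesssim N^{-0.48}\mathfrak E^{1/2}.$$
So the projection costs $\lesssim\ell^3\mathfrak E^{1/2}\|\eta\|_4^2+N^{-0.48}\mathfrak E^{1/2}\|\eta\|_6^3$. Young's inequality now gives $\mathbb E\mathfrak E\lesssim\mathbb E\|g\|^2+\ell^K\mathbb E\|\eta\|_4^4+N^{-1}$. ∎

**Lemma 7.3.** *Let $\kappa$ be a sufficiently large fixed power of $\ell$. For any random $h\in\mathcal X_N$ such that $\|h\|_\infty$ has $L^{100}$ norm at most $N$, the Bregman remainder*
$$\mathsf B=\widehat U(\psi)-\widehat U(\psi+h)+\langle\nabla\widehat U(\psi+h),h\rangle$$
*satisfies*
$$\mathbb E\,\mathsf B\ge c\,\mathbb E\|h\|_4^4-C\kappa\,\mathbb E\|h\|^2-C\kappa^{-5/4}\mathcal I-CN^{-1/2}.$$

*Proof.* Expanding with $\psi=\varphi+\eta$, and using Lemma 4.4 for the second-order part,
$$\mathsf B\ge\tfrac12\|h\|_{H^1}^2-\ell\|h\|^2+\lambda\int\Big(\tfrac32\mathsf H_2(\varphi)h^2+2\varphi h^3+3\varphi\eta h^2+\big[\tfrac32\eta^2h^2+2\eta h^3+\tfrac34h^4\big]\Big).$$
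The square bracket is at least $\frac1{20}(\eta^2h^2+h^4)$. By (7.1) for $h$, the first two terms of the integral are absorbed at a cost $C\ell^4\|h\|^2$.

For the third, write $\eta=\eta_1+\eta_2$, where $\eta_1$ is $\eta$ clipped to $[-\kappa^{1/4},\kappa^{1/4}]$. Then $|\eta_i|\le|\eta|$, $\|\nabla\eta_1\|\le\|\nabla\eta\|$ and $\|\nabla\eta_2\|^2\lesssim\kappa^{-1/2}\mathfrak E$. By (4.6) and the lattice product rule,
$$\Big|\int\varphi\eta_ih^2\Big|\lesssim\ell\,\|\eta_ih^2\|_1^{1/2}\Big(\|\nabla\eta_i\|\|h\|_4^2+\|\eta h\|\|h\|_{H^1}\Big)^{1/2}.$$
Since $\|\eta_ih^2\|_1\le\|\eta h\|\|h\|$, the last term is again absorbed at a cost $C\ell^4\|h\|^2$. For $i=1$ we also have $\|\eta_1h^2\|_1\le\kappa^{1/4}\|h\|^2$. What remains is a constant times
$$\ell\kappa^{1/8}\|h\|\|h\|_4\|\nabla\eta\|^{1/2}+\ell\kappa^{-1/8}\|\eta h\|^{1/2}\|h\|^{1/2}\|h\|_4\,\mathfrak E^{1/4}.$$
By Young's inequality, this is at most a small multiple of $\|h\|_4^4+\|\eta h\|^2$, plus
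$$C\kappa\|h\|^2+C\ell^4\kappa^{-3/2}\big(\|\nabla\eta\|^2+\mathfrak E\big).$$
Apply Lemma 7.2. ∎

**Proposition 7.4.** *With $\mathcal W=\sup_{t\in I'}W_2^2(\operatorname{Law}(\Pi\varphi_t),\sigma)$,*
$$H-\operatorname{Ent}(\sigma|\nu_N)\lesssim\delta H+\kappa^{-5/4}\mathcal I+\min\{\kappa\mathcal W,\kappa^2L^3\}+N^{-1/4}.$$

*Proof.* Apply (E4) to the process $Y$ of level $N$, with $\psi=Y_t^\varphi-h_t\sim\sigma$. Since $h_t$ is a function of $Y_t$, Proposition 6.2(3) lets us replace the acceleration by
$$-\nabla\widehat U(Y^\varphi)-\gamma Y^\pi+u-n'-n''+o',\qquad\int\mathbb E\|o'\|^2\le N^{-1/2}.$$
We have $-\langle h,\nabla\widehat U(Y^\varphi)\rangle=\widehat U(\psi)-\widehat U(Y^\varphi)-\mathsf B$. By Lemma 4.4 and Proposition 6.2, the energy terms combine with the differential entropies in (E4) to give
$$\operatorname{Ent}(\sigma|\nu_N)-\operatorname{Ent}(\Pi\varphi_t|\nu_N),$$
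up to $N^{-1/4}$ in $L^1(I)$. Moreover, by (6.1) and the chain rule,
$$\operatorname{Ent}(\Pi\varphi_t|\nu_N)\ge(1-\delta)H-\mathcal E_N(t)-\operatorname{Ent}_v(z_t).$$
Likewise $\operatorname{Ent}_v(Y_t)\le\operatorname{Ent}_v(z_t)$, up to $O(N^{-2})$ in $L^1(I)$.

By Lemma 6.1 and Young's inequality, the remaining pairings with $h$ are at most
$$\tfrac c2\mathbb E\|h\|_4^4+C\kappa\,\mathbb E\|h\|^2+C\big(\operatorname{Ent}_v(Y_t)+\mathbb E\|u\|^2+\mathbb E\|o'\|^2+\mathcal E_N(t)+N^{-1/3}\big),$$
where $c$ is the constant of Lemma 7.3. Test against a smooth probability density $\theta$ supported in $I'$ with $|\theta''|\lesssim\theta^{1/2}$. Lemma 7.3, Proposition 7.1 and (6.1) give
$$H-\operatorname{Ent}(\sigma|\nu_N)+\frac c2\int\theta\,\mathbb E\|h\|_4^4\lesssim\delta H+\kappa^{-5/4}\mathcal I+\kappa\int\theta^{1/2}\,\mathbb E\|h\|^2+N^{-1/4}.$$
On the one hand, $\mathbb E\|h_t\|^2\le2\mathcal W+N^{-100}$. On the other, $\|h\|^2\le L^{3/2}\|h\|_4^2$, so the quartic term absorbs the last integral at a cost $C\kappa^2L^3$. ∎

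### 7.3. Proof of Proposition 3.4

Recall that $\kappa\lesssim(\rho^{-1}+\log L+\log(1+H))^K$.

*Large entropy.* Take $\sigma=\nu_N$ in Proposition 7.4. Then $H\lesssim\delta H+\kappa^2L^3$. If $H\ge H_0:=C\Lambda^K$, with $C,K$ large, this forces $\delta\ge c$.

*Moderate entropy.* Let $H\le H_0$, so that $\kappa\lesssim(\rho^{-1}+\log L)^K$. Let $\sigma_s$ be the law at time $s$ of the Glauber dynamics of $\nu$, started from the law of $\varphi_{1/2}$. Its density is at most $e^{2H}$. For $s>0$ the density is positive and has bounded gradient, because the lattice potential is semiconvex at fixed $\varepsilon$. Put
$$G(s)=(1+\delta)H-\operatorname{Ent}(\sigma_s|\nu).$$
The standard identities for this gradient flow [OV, AGS], together with (2.2) and (6.1), give
$$G'(s)=\mathcal I(\sigma_s),\qquad W_2^2(\sigma_0,\sigma_s)\le sG(s),\qquad(1-e^{-2\rho s})H\le G(s)\le2H.$$
Let $s_0=c_0/\kappa$, with $c_0$ small. By the mean value theorem for $\log G$, there is $s\in[s_0/2,s_0]$ with
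$$\mathcal I(\sigma_s)\le\frac2{s_0}\log\Big(\frac4{\rho s_0}\Big)G,\qquad G:=G(s)\ge\frac{\rho s_0H}2.$$

Let $\sigma$ be the marginal of $\sigma_s$ on $\mathcal X_N$. Taking a marginal decreases entropy, Fisher information and $W_2$. The law of $\varphi_t$ solves a continuity equation with velocity $\mathbb E[\pi_t|\varphi_t]$. By (6.1), its values at any two times are within squared distance $C\delta H$. Hence $\mathcal W\lesssim\delta H+s_0G$. Proposition 7.4 becomes
$$G\lesssim\kappa\delta H+\Big(c_0+c_0^{-1}\kappa^{-1/4}\log\frac{4\kappa}{\rho c_0}\Big)G+N^{-1/4}.$$
Choose $c_0$ small, and then the constant in $\ell$ large; recall that $\kappa\ge\rho^{-1}$. The term in $G$ on the right is absorbed, and we obtain
$$\rho H/\kappa\lesssim\kappa\delta H+N^{-1/4}.$$
By the choice of $N$, the last term is negligible compared with $\rho/\kappa$. Therefore $\delta\ge c\rho/\kappa^2$.

In both cases, a failure of the inequality forces $\delta\ge c(\rho^{-1}+\log L)^{-K}$. This proves the proposition. ∎

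## Appendix A. Proof of Lemma 4.1

We ignore factors $C\ell_M^K$. For a convolution operator, the $L^\infty$ operator norm bounds all $L^r$ operator norms. The projection $\Pi_M$ is convolution with a product of three Dirichlet kernels. So $\Pi_M$ and $\nabla\Pi_M$ have norms $1$ and $M$.

For $\Gamma(1-\Pi_M)\Pi_{8M}$, write $\Gamma=\int_0^\infty e^{-tA}dt$. For $t\le C\ell_M/M^2$, use that $e^{-tA}$ contracts $L^\infty$. For larger $t$, pass through $L^2$, where $A\ge cM^2$ on the range of $1-\Pi_M$. This gives the norm $M^{-2}$, and the same bound follows for $\dot\Gamma_s$ and $D_s\Pi_{8M}$. Writing $(1-\Pi_M)g=\Gamma(1-\Pi_M)(g+\nabla^*\nabla g)$, with lattice differences, gives the last claim of the lemma.

The kernel of $D_s^{\circ2}$ is nonnegative, with integral at most $L^{-3}\sum_{|k|>M}\omega_k^{-4}\lesssim M^{-1}$.

It remains to show that $\mathsf m=b-6\lambda^2D_s^{\circ3}$ has norm $1$ on $\mathcal X_{2M}$. We have
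$$\mathsf mg(x)=\Big(b-6\lambda^2\int D_s(x')^3\Big)g(x)-6\lambda^2\int D_s(x')^3\big(g(x-x')-g(x)\big),$$
with integrals over $x'$. Since $L^{-3}\sum_l\omega_l^{-2}\omega_{k-l}^{-2}\lesssim\omega_k^{-1}$,
$$0\le\int\big(\Gamma(x')^3-D_s(x')^3\big)\lesssim L^{-3}\sum_{|k|\le2M}\omega_k^{-3}\lesssim\ell_M.$$
In the second term, the increment of $g$ is at most $\min(1,M|x'|)\|g\|_\infty$, and $|D_s|\le\Gamma+|\Gamma_s|$ pointwise. The bound $\Gamma(x)\lesssim e^{-c|x|}/(|x|+\varepsilon)$ gives $\int\Gamma(x')^3\min(1,M|x'|)\lesssim\ell_M$. Interpolating between $L^2$ and $L^\infty$ in each shell gives $\|\Gamma_s\|_3\lesssim\ell_M$.

Finally $\Gamma_s(0)\lesssim M$, so $\|\mathsf H_i\|_\infty\lesssim(\mathsf bM^{1/2})^i$. Differentiating $W_s$ and using these operator bounds proves the lemma. ∎

## Appendix B. The resonance estimate

We prove (5.1), ignoring powers of $L$. By Wick's theorem,
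$$\mathbb E_{\rm Gauss}\,\bar{\mathsf g}^2\lesssim\sum_\pm\ \sum_{k_1+k_2+k_3=k}\frac{\min\{1,(\tau|\omega_1\pm\omega_2\pm\omega_3|)^{-2}\}}{\omega_1^2\omega_2^2\omega_3^2},$$
where $\omega_i=\omega_{k_i}$ and $M<\max|k_i|\le2M$. We may assume $|k|\le M^{1/2}$, so two of the $|k_i|$ are at least $M/4$. Let $\alpha=1/320$.

Triples with $\min|k_i|\le M^{1-\alpha}$ contribute $\lesssim M^{-\alpha}$. The total weight of all triples is $O(1)$, so the terms with $|\omega_1\pm\omega_2\pm\omega_3|>M^{0.95}$ contribute $\lesssim M^{-0.1}$.

For the remaining terms, after relabeling, $|\omega_1+\omega_2-\omega_3|\le M^{0.95}$. Put $x=\mathsf s(k_1)$ and $y=\mathsf s(k_2)$, with Euclidean norms and unit vectors $\hat x,\hat y$. Each $\mathsf s_i$ is even and subadditive, so $\omega_3\le|x+y|+CM^{1/2}$. Hence $|x|+|y|-|x+y|\lesssim M^{0.95}$. The identity
$$(|x|+|y|)^2-|x+y|^2=|x||y|\,|\hat x-\hat y|^2$$
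shows that $y$ lies within $\mathsf d=CM^{0.975+\alpha}$ of the ray through $x$.

Fix $k_1$, and fix the coordinate of $k_2$ for which $\hat x$ is largest. The other two components of $y$ are then confined to intervals of length $O(\mathsf d)$. For $0\le u<u'\le\min(2M,1/2\varepsilon)$,
$$2\varepsilon^{-1}(\sin\pi\varepsilon u'-\sin\pi\varepsilon u)\gtrsim(u'-u)^2/M.$$
So each interval allows $\lesssim(\mathsf dM)^{1/2}$ values of the corresponding coordinate of $k_2$. There are therefore $\lesssim M^5\mathsf d$ such triples, each of weight $\lesssim M^{-6+6\alpha}$. They contribute $\lesssim M^{7\alpha-0.025}=M^{-\alpha}$. ∎

## Appendix C. From small sets to hypercontractivity

The passage from a spectral gap and hyperboundedness to entropy decay is classical; see [Wa].

*Spectral gap.* Let $\mu(E)\le\frac12$. The function $f=\mathcal P_1^*\mathbf 1_E$ has values in $[0,1]$ and mean $\mu(E)$. By Proposition 3.4,
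$$\|f\|_{L^2}^2\le\sup_{\mu(E')=\mu(E)}\int_{E'}f\,d\mu\le2^{-\delta}\mu(E).$$
So the reversible kernel $\mathcal P_1\mathcal P_1^*$ has conductance at least $\delta/2$. By Cheeger's inequality [LS], $\mathcal P_1$ has norm at most $1-c\delta^2$ on centered functions in $L^2$.

*Hyperboundedness.* Let $\theta=(1+\delta)/(2+\delta)$. Interpolating Proposition 3.4 with the trivial bound $\min_i\mu(E_i)$ gives
$$\mathbf P(z_0\in E_0,z_1\in E_1)\le2(\mu(E_0)\mu(E_1))^\theta$$
for all Borel sets. Take $r=1+1/(2\theta)$. The layer cake formula and Markov's inequality give $|\langle f,\mathcal P_1g\rangle|\le C\delta^{-2}\|f\|_{L^r}\|g\|_{L^r}$. Hence $\|\mathcal P_1\|_{2\to2+\delta/3}\le C\delta^{-2}$. Interpolating with $L^\infty$ and iterating, we find $n\lesssim1/\delta$ with $\|\mathcal P_n\|_{2\to4}\le(C\delta^{-2})^n$.

*Proof of Theorem 3.1.* By these two bounds, there is $T\lesssim\delta^{-4}$ such that $\|\mathcal P_Tg\|_{L^4}\le\frac12\|g\|_{L^2}$ for centered $g$. For a constant $\alpha$ and $\tilde g=\mathcal P_Tg$,
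$$\mathbb E(\alpha+\tilde g)^4\le\alpha^4+8\alpha^2\|\tilde g\|_{L^2}^2+3\|\tilde g\|_{L^4}^4\le(\alpha^2+\|g\|_{L^2}^2)^2.$$
Thus $\|\mathcal P_T\|_{2\to4}=1$. Interpolation with $L^1$ and $L^\infty$ gives $\|\mathcal P_T\|_{p\to q}=1$ in two cases: for $p\le2$ with $1-\frac1q=\frac32(1-\frac1p)$, and for $p\ge2$ with $q=2p$. In both cases $q-1\ge\frac32(p-1)$, and we iterate. The operator $\mathcal P_t^*$ is conjugate to $\mathcal P_t$ by $\pi\mapsto-\pi$. ∎

*Proof of Theorem 3.2.* For a bounded probability density $f$, differentiating the first of these bounds at $p=1$ gives $\operatorname{Ent}_\mu(\mathcal P_T^*f)\le\frac23\operatorname{Ent}_\mu(f)$. Truncation and lower semicontinuity extend this to all densities of finite entropy. Iterate, and use the bounds on $\rho$ recalled in §2.1. ∎

*Proof of Corollary 3.3.* Tightness follows from (2.3). Theorem 3.1 is equivalent to the bound $|\mathbb E f(z_0)g(z_t)|\le\|f\|_{L^{q'}}\|g\|_{L^p}$. This passes to weak limits for bounded continuous $f,g$, and extends by density. The entropy bound follows by differentiating the interpolated norm bounds at $p=1$, as above. ∎
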